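# The second-order term for equiangular lines with a fixed angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_\alpha(d)$ be the maximum number of equiangular lines in $\mathbb R^d$ with angle $\arccos\alpha$. When $(1-\alpha)/(2\alpha)$ is not the spectral radius of a graph, we prove $N_\alpha(d)\le d+O_\alpha(d/\log^2 d)$. For infinitely many such angles we prove $N_\alpha(d)\ge d+\Omega_\alpha(d^{1/3})$. The previous error terms were $O(d/\log\log d)$ and $\Omega(\log\log d)$. We also show that the maximum second eigenvalue multiplicity of a connected bounded-degree graph is $O(n/\log^2 n)$, and is $n^{1-o(1)}$ for infinitely many $n$.

## 1. Introduction

Throughout, $0<\alpha<1$ and $\lambda=(1-\alpha)/(2\alpha)$. Let $k=k(\lambda)$ be the least order of a graph with spectral radius $\lambda$, with $k=\infty$ if there is none. Eigenvalues of graphs are adjacency eigenvalues, $J$ is the all-ones matrix, and $C$ is a large absolute constant.

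### Previous results

Jiang and Polyanskii [11] proved that $N_\alpha(d)=\frac{k}{k-1}d+O_\alpha(1)$ for $\lambda\le\sqrt{2+\sqrt5}$, where the coefficient is $1$ if $k=\infty$. They conjectured this for all $\lambda$. To our knowledge, the best subsequent results are as follows.

* **Finite $k$.** Jiang, Tidor, Yao, Zhang and Zhao [12] proved $N_\alpha(d)=\lfloor k(d-1)/(k-1)\rfloor$ for large $d$. Balla [1] lowered the threshold on $d$, but it remains doubly exponential in $k$. When $1/\alpha$ is an odd integer, Balla and Bucić [2] showed that $d>2^{\alpha^{-20}}$ suffices. See [8] for a recent account.
* **Infinite $k$.** The general upper bound is $d+O_\alpha(d/\log\log d)$ [12]. Schildkraut [16] disproved the conjecture by obtaining $d+\Omega(\log\log d)$ lines for infinitely many such $\alpha$.
* **Multiplicity.** The second eigenvalue of a connected bounded-degree graph on $n$ vertices has multiplicity $O(n/\log\log n)$ [12]. For regular graphs the bound is $n/\log^{1/5-o(1)}n$ [14]. The best construction has multiplicity of order $\sqrt{n/\log n}$ [10]. Improving the upper bound is posed as an open problem in [17].

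For $\lambda<3/\sqrt2$, Ge and Liu [7] proved that the multiplicity is bounded. We claim no improvement in that range.

### New results

**Theorem 1.**

(a) If $k=\infty$ and $d\ge(2/\alpha)^C$, then
$$N_\alpha(d)\le d+\frac{C\,d}{\alpha^4\log^2 d}.$$

(b) If $k<\infty$ and $d\ge(2/\alpha)^{Ck}$, then $N_\alpha(d)=\lfloor k(d-1)/(k-1)\rfloor$.

(c) If $\lambda$ is algebraic and has a conjugate of larger absolute value, then $k=\infty$ and $N_\alpha(d)\le d+O_\alpha(d^{1-c})$ for some $c=c(\alpha)>0$.

For $\alpha=1/(2k-1)$, the threshold in (b) is $2^{O(k\log k)}$.

**Theorem 2.** Let $\theta>0$ be a totally real algebraic number that is the largest of its conjugates. There are infinitely many positive integers $K$ such that, for $\lambda=K\theta$ and all sufficiently large $d$,
$$N_\alpha(d)\ge d+c_\alpha d^{1/3},\qquad c_\alpha>0.$$

Taking $\theta=\sqrt2-1$ and applying Theorem 1(c), we obtain infinitely many angles with $k=\infty$ and
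$$\Omega(d^{1/3})\le N_\alpha(d)-d\le O(d^{1-c}).$$

Theorem 1 rests on the following bound, which applies in particular to the second eigenvalue.

**Theorem 3.** Let $G$ be a connected graph on $n\ge2$ vertices with maximum degree at most $\Delta$, where $\Delta\ge2$. If at most $\sqrt n$ eigenvalues of $G$ exceed a real number $\lambda$, then $\lambda$ has multiplicity at most
$$Cn\cdot\min\left\{\frac{\Delta}{\log^2n},\ \frac{\log\Delta}{\log n}\right\}.$$

No bound of the form $n^{1-c}$ is possible here.

**Theorem 4.** For infinitely many $n$ there is a connected $n$-vertex graph of maximum degree at most $4$ whose second eigenvalue has multiplicity at least $n\exp\big(-C\sqrt{\log n\log\log n}\big)$.

The method of [12] also counts eigenvalues close to the second one, and for that count $n/\log\log n$ is sharp [10]. We instead use the exact eigenvalue equation, which is preserved by diagonal rescaling, and we choose the rescaling by a fixed-point argument.

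Theorems 1, 3 and 4 use only textbook facts. Theorem 2 also uses three published results, stated in Section 5. Auxiliary notation is local to each section.

## 2. The nullity of a locally positive definite matrix

A *Z-matrix* is a real symmetric matrix with nonpositive off-diagonal entries. Its graph joins distinct $u,v$ when the $(u,v)$ entry is nonzero. Let $B_R(v)$ be the ball of radius $R$ about $v$ in this graph. A matrix is *positive definite on $U$* if its principal submatrix on $U$ is positive definite. Inequalities between vectors are entrywise.

**Theorem 5.** Let $L$ be an $n\times n$ Z-matrix, and let $R,\ell\ge1$ and $\Delta\ge2$ be integers.

(i) If $L$ is positive definite on every ball of radius $2R$, then $\dim\ker L\le12n/R$.

(ii) If the graph of $L$ has maximum degree at most $\Delta$, and $L$ is positive definite on every set of size at most $\Delta^316^\ell$, then $\dim\ker L\le18\Delta n/\ell^2$.

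Suppose a Z-matrix $M$ is positive definite on $U$. Write $\Gamma_U$ for the inverse of its principal submatrix on $U$, extended by zeros. For $v\in U$,
$$\Gamma_U(v,v)=\max\{2f(v)-f^TMf:\ \operatorname{supp}f\subseteq U\},\tag{1}$$
with unique maximizer $\Gamma_Ue_v$. Thus $\Gamma_U(v,v)$ is nondecreasing in $U$. Replacing $f$ by $|f|$ does not decrease the objective, so $\Gamma_U$ has nonnegative entries. Consequently
$$M\Gamma_Ue_v\le e_v,\quad\text{with equality on }U.\tag{2}$$

### 2.1 A criterion for small nullity

For each index $v$, let $\mathcal W_v$ and $\mathcal U_v$ be nonempty families of sets containing $v$. Assume that $L$ is positive definite on all these sets. Given a nonnegative diagonal matrix $D$, put $M=L+D$. Using the matrices $\Gamma$ of $M$, define
$$w(v)=\max_{W\in\mathcal W_v}\Gamma_W(v,v),\qquad w^*(v)=\max_{U\in\mathcal U_v}\Gamma_U(v,v).$$

**Lemma 6.** Let $\varepsilon>0$. Suppose that for every such $D$ and every $v$ there is a vector $\phi\ge0$, supported in a member of $\mathcal W_v$, such that
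$$r:=e_v-M\phi\ge0,\qquad \sum_u r(u)^2w(u)\le\varepsilon\,w^*(v).\tag{3}$$
Then $\dim\ker L\le12\varepsilon n$.

*Proof.* Put $p=4\varepsilon$. We may assume $p<1$. By (1), $w(u)\ge1/(L_{uu}+D_{uu})$. Hence the continuous map $D\mapsto\operatorname{diag}(p/w(u))$ sends the box
$$0\le D_{uu}\le pL_{uu}/(1-p)$$
into itself. By Brouwer's theorem we can fix $D$ with
$$D_{uu}\,w(u)=p\quad\text{for all }u.$$

Fix $v$ and take $\phi,r$ as in (3), with $\phi$ supported in $W\in\mathcal W_v$. Then
$$r^TD^{-1}r\le w^*(v)/4.\tag{4}$$
Also $\phi=\Gamma_W(e_v-r)\le\Gamma_We_v$. Since $L$ is positive definite on $W$,
$$\phi^TD\phi\le\phi^TM\phi\le\phi(v)\le w(v).\tag{5}$$

Let $U\in\mathcal U_v$ attain $w^*(v)$, and put $g=\Gamma_Ue_v$. Then $g^TDg\le g^TMg=w^*(v)$. By (2), (4), (5) and Cauchy–Schwarz,
$$w^*(v)=g(v)=g^TM\phi+g^Tr\le w(v)+\tfrac12w^*(v).$$
Thus $w^*(v)\le2w(v)$.

Now let $f\in\ker L$. Then $Mf=Df$, so $f(v)=\phi^TDf+r^Tf$. By (4) and (5),
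$$|f(v)|\le(1+2^{-1/2})\sqrt{w(v)}\,\sqrt{f^TDf}.$$
Therefore $D_{vv}f(v)^2\le3p\,f^TDf$. This says that every diagonal entry of the orthogonal projection onto $D^{1/2}\ker L$ is at most $3p$. Taking the trace proves the lemma. ∎

### 2.2 Proof of Theorem 5(i)

Take $\mathcal W_v=\{B_R(v)\}$ and $\mathcal U_v=\{B_{2R}(v)\}$. Fix $D$ and $v$, and put $\Gamma=\Gamma_{B_{2R}(v)}$. For $1\le j\le R$ let
$$\phi_j=\Gamma_{B_{j-1}(v)}e_v,\qquad r_j=e_v-M\phi_j.$$
By (2), $r_j$ is nonnegative and is supported at distance exactly $j$ from $v$. For $u$ in its support, $B_R(u)\subseteq B_{2R}(v)$, so $w(u)\le\Gamma(u,u)$. Since $\Gamma r_j=\Gamma e_v-\phi_j$ and $r_j^T\phi_j=0$,
$$\sum_u r_j(u)^2w(u)\le r_j^T\Gamma r_j=\Gamma(v,v)-\phi_j(v)\le w^*(v).$$
The $r_j$ have disjoint supports. Hence $\phi=\frac1R\sum_j\phi_j$ satisfies (3) with $\varepsilon=1/R$. ∎

### 2.3 Proof of Theorem 5(ii)

Put $b=4^\ell\Delta$. Let $\mathcal W_v$ consist of the sets containing $v$ of size at most $b$. Let $\mathcal U_v$ consist of those of size at most $\Delta b^2=\Delta^316^\ell$. Fix $D$ and $v$, and write $w^*=w^*(v)$. We verify (3) with $\varepsilon=3\Delta/(2\ell^2)$.

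**Step 1: a pointwise inequality.** For $U\in\mathcal U_v$, put $\sigma(u)=\sqrt{\Gamma_U(u,u)}$, which vanishes outside $U$. We claim that
$$\sigma(u)(M\sigma)(u)\ge1-\Delta/2\qquad(u\in U).\tag{6}$$

Let $\tilde M=(\sigma(u)M_{ux}\sigma(x))_{u,x\in U}$. Its inverse $\rho$ has unit diagonal, and $0\le\rho_{ux}<1$ for $u\ne x$. The Schur complement of $\tilde M$ onto $\{u,x\}$ is the inverse of the corresponding $2\times2$ block of $\rho$. Its off-diagonal entry is therefore $-\rho_{ux}/(1-\rho_{ux}^2)$.

This Schur complement is obtained from the $\{u,x\}$ block of $\tilde M$ by subtracting an entrywise nonnegative matrix. So $|\tilde M_{ux}|\le\rho_{ux}/(1-\rho_{ux}^2)$, which gives $|\tilde M_{ux}|(1-\rho_{ux})\le1/2$. Hence
$$1=\sum_x\tilde M_{ux}\rho_{ux}=\sum_x\tilde M_{ux}+\sum_{x\ne u}|\tilde M_{ux}|(1-\rho_{ux})\le\sigma(u)(M\sigma)(u)+\frac\Delta2 .$$

**Step 2: obstacle problems.** We use a variational problem of the kind that describes the divisible sandpile [13]. For $j\ge1$ put $\tau_j=2^{-j}\sqrt{w^*}$. Let $\phi_j=\phi_j^U$ be the unique maximizer of
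$$2\phi(v)-\phi^TM\phi-2\tau_j\sum_{u\in U}\frac{\phi(u)}{\sigma(u)}$$
over vectors $\phi\ge0$ supported in $U$. By (1), the maximum $E_j$ lies in $[0,w^*]$. Put
$$r_j=e_v-M\phi_j,\qquad y_j(u)=\sigma(u)r_j(u),\qquad m_j=\sum_{u\in U}\frac{\phi_j(u)}{\sigma(u)}.$$

The first-order conditions give $y_j\le\tau_j$, with equality on $\operatorname{supp}\phi_j$. Wherever $\phi_j(u)=0$ we have $r_j(u)\ge0$, because $M$ is a Z-matrix. Thus $r_j\ge0$ and $0\le y_j\le\tau_j$ everywhere.

Using $\phi_j$ as a competitor in problem $j+1$ gives $E_{j+1}\ge E_j+\tau_jm_j$. Hence $\sum_j\tau_jm_j\le w^*$. By (6),
$$\|y_j\|_1=\sigma(v)-(M\sigma)^T\phi_j\le\sqrt{w^*}+(\Delta/2-1)m_j.$$
Therefore
$$\sum_{j\ge1}\tau_j\|y_j\|_1\le\Delta w^*/2.\tag{7}$$

This has two consequences. First, $\tau_j|\operatorname{supp}\phi_j|\le\|y_j\|_1$ and $\tau_j^2\ge4^{-\ell}w^*$ for $j\le\ell$. So the set
$$X(U):=\bigcup_{j\le\ell}\operatorname{supp}\phi_j^U$$
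has size at most $b/2$. Second, $y_i^Ty_j\le\tau_j\|y_i\|_1$, so
$$\Big\|\sum_{j\le\ell}y_j\Big\|_2^2\le\sum_i\|y_i\|_1\Big(\tau_i+2\sum_{j>i}\tau_j\Big)\le\frac{3\Delta w^*}2.\tag{8}$$

**Step 3: $X(U)$ is nondecreasing in $U$.** Let $U\subseteq U'$ belong to $\mathcal U_v$, and use primes for the objects attached to $U'$. Then $\sigma\le\sigma'$, while $\tau_j$ is unchanged. Write $z=\phi_j-\phi_j'=z_+-z_-$ in terms of its positive and negative parts. On $\operatorname{supp}z_+\subseteq\operatorname{supp}\phi_j$ we have
$$Mz=r_j'-r_j\le\tau_j/\sigma'-\tau_j/\sigma\le0.$$
Since $z_+^TMz_-\le0$, it follows that $0\ge z_+^TMz\ge z_+^TMz_+$. Thus $z_+=0$, and $X(U)\subseteq X(U')$.

**Step 4: choosing $U$.** For every $u$ choose $W(u)\in\mathcal W_u$ attaining $w(u)$. For a set $X$, let $\bar X$ consist of $v$, the elements of $X$, and the neighbours of $X$. Put $U(X)=\bigcup_{u\in\bar X}W(u)$. If $|X|\le b/2$, then
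$$|U(X)|\le\big((\Delta+1)b/2+1\big)b\le\Delta b^2,$$
so $U(X)\in\mathcal U_v$.

Define $X_0=\emptyset$ and $X_{i+1}=X(U(X_i))$. By Steps 2 and 3 this sequence is well defined and nondecreasing. It therefore stabilizes, giving sets with $X=X(U)$ and $U=U(X)$.

For this $U$, let $\phi=\frac1\ell\sum_{j\le\ell}\phi_j^U$. It is supported in $X\cup\{v\}\in\mathcal W_v$. Its residual $r$ is nonnegative and supported in $\bar X$. For $u\in\bar X$ we have $W(u)\subseteq U$, so $w(u)\le\sigma(u)^2$. Now (8) gives (3) with $\varepsilon=3\Delta/(2\ell^2)$, and Lemma 6 completes the proof. ∎

## 3. Proof of Theorem 3

We may assume $n\ge2^{40}$ and $\Delta\le n^{1/20}$, since otherwise the bound is trivial. We begin with a deletion argument in the spirit of [12, 2].

Put $s=n^{1/4}$. Call a vertex set *heavy* if it has size at most $s+1$ and induces a graph of spectral radius greater than $\lambda$. Take a maximal family of heavy sets at pairwise distance at least $2$. By interlacing it has at most $\sqrt n$ members. Delete all vertices within distance $2$ of these sets, and call the remaining graph $G'$. The number of deleted vertices is at most
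$$\sqrt n\,(s+1)(\Delta^2+1)\le4n^{0.85}.$$
By interlacing, the multiplicities of $\lambda$ in $G$ and $G'$ differ by at most this number.

The matrix $L=\lambda I-A_{G'}$ is positive definite on every set of size at most $s$. Otherwise some connected set of at most $s$ vertices of $G'$ has spectral radius at least $\lambda$. Since $G$ is connected, we can add a neighbouring vertex of $G$ to this set. By Perron–Frobenius the new set is heavy. It is at distance at least $2$ from the family, contradicting maximality.

A ball of radius $2R$ has at most $\Delta^{3R}$ vertices. Hence Theorem 5 applies to $L$ with
$$R=\lfloor\tfrac1{12}\log_\Delta n\rfloor,\qquad\ell=\lfloor\tfrac1{40}\log_2n\rfloor.$$
Since $n^{0.85}=O(n/\log^2n)$, Theorem 3 follows. ∎

We record one more consequence. Suppose that $\lambda>0$ is algebraic and has a conjugate $\lambda'$ with $|\lambda'|>\lambda$. Then $\lambda$ and $\lambda'$ have the same multiplicity $m'$ in $G'$. Every ball of radius $R$ in $G'$ has spectral radius less than $\lambda$, so
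$$m'|\lambda'|^{2R}\le\operatorname{tr}A_{G'}^{2R}\le n\lambda^{2R}.$$
Thus, under the hypotheses of Theorem 3, the multiplicity of $\lambda$ in $G$ is
$$O_{\lambda,\Delta}(n^{1-c})\quad\text{for some }c=c(\lambda,\Delta)>0.\tag{9}$$

## 4. Proof of Theorem 1

Choose unit vectors $v_1,\dots,v_n$ along equiangular lines, and join $i$ to $j$ when $\langle v_i,v_j\rangle=-\alpha$. If $A$ is the adjacency matrix of this graph, then the Gram matrix is $2\alpha(\lambda I-A+J/2)$. Conversely, an $n$-vertex graph for which $\lambda I-A+J/2$ is positive semidefinite of rank at most $d$ gives $n$ such lines in $\mathbb R^d$.

Polynomial degree bounds for this graph are due to Balla [1]; see also [2]. We include a short proof following his projection method.

**Lemma 7.** The signs of the $v_i$ can be chosen so that the maximum degree is at most $4\alpha^{-4}$.

*Proof.* The matrices $v_iv_i^T$ have Gram matrix $(1-\alpha^2)I+\alpha^2J$ in the Frobenius inner product. For a matrix $Z$, let $y_i$ be $v_i^TZv_i$ minus the mean of these $n$ numbers. Then
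$$\|y\|^2=\Big\langle Z,\sum_iy_iv_iv_i^T\Big\rangle\le\|Z\|_F\|y\|,$$
so $\|y\|\le\|Z\|_F$.

Let $z$ be a unit eigenvector for the largest eigenvalue $nc^2$ of $S=\sum_iv_iv_i^T$, where $c>0$. Since $nc^2\ge\operatorname{tr}S^2/\operatorname{tr}S\ge\alpha^2n$, we have $c\ge\alpha$. Choose the signs so that $a_i=\langle v_i,z\rangle\ge0$.

Taking $Z=zz^T$ gives $\sum_i(a_i^2-c^2)^2\le1$, and hence $\sum_i(a_i-c)^2\le\alpha^{-2}$. For $Z=zv_u^T$ the mean is $c^2a_u\ge0$, while $v_i^TZv_i=-\alpha a_i$ for each neighbour $i$ of $u$. Hence $\sum_{i\sim u}a_i^2\le\alpha^{-2}$. Summing $c^2\le2a_i^2+2(a_i-c)^2$ over $i\sim u$ gives $\alpha^2\deg u\le4\alpha^{-2}$. ∎

The rest of the deduction follows [12]. Let $n=N_\alpha(d)$; the empty graph shows that $n\ge d$. Take the graph from Lemma 7 and put $L=\lambda I-A$.

**Case 1: $L$ is positive semidefinite.** Let $t$ be the number of components with spectral radius $\lambda$. Their Perron vectors form a basis of $\ker L$, and $\ker(L+J/2)=\ker L\cap\mathbf 1^\perp$. So $n-d\le\max(t-1,0)$. If $k=\infty$, this gives $n=d$. If $k<\infty$, then $t\le n/k$, and since $d\ge k$ we get $n\le k(d-1)/(k-1)$.

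**Case 2: some component $G_1$ has spectral radius greater than $\lambda$.** The form $L$ is nonnegative on $\mathbf 1^\perp$, so exactly one eigenvalue of $A$ exceeds $\lambda$. Every other component has spectral radius less than $\lambda$. Otherwise a combination of two Perron vectors would lie in $\mathbf 1^\perp$ and make the form negative.

Hence $n-d\le1+m$, where $m$ is the multiplicity of $\lambda$ in $G_1$. Theorem 3 gives, with an absolute constant $C_1$,
$$n-d+1\le\delta n,\qquad\delta=C_1\min\left\{\frac1{\alpha^4\log^2d},\frac{\log(2/\alpha)}{\log d}\right\}.$$
In (a) we have $\delta\le1/2$, so $n\le2d$ and $n-d\le2\delta d$. In (b) we have $\delta\le1/k$, so $n\le k(d-1)/(k-1)$.

This proves (a) and the upper bound in (b). In (c), $k=\infty$ because every conjugate of a graph eigenvalue is an eigenvalue of the same graph. The bound in (c) follows by using (9) in Case 2, together with $n\le2d$.

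For the lower bound in (b), take $t=\lfloor(d-1)/(k-1)\rfloor$ copies of a $k$-vertex graph with spectral radius $\lambda$. Add isolated vertices to reach $d-1+t=\lfloor k(d-1)/(k-1)\rfloor$ vertices. Then $L$ is positive semidefinite of rank at most $d-1$, so $L+J/2$ gives the required lines. ∎

## 5. Proof of Theorem 2

As in Schildkraut's construction [16], the repeated eigenvalue comes from a signed matrix, which a double cover turns into a graph. We obtain polynomial multiplicity from the Weil representation.

Let $Q$ be an even power of an odd prime, and put $\mathbb F=\mathbb F_Q$. For $h\ge1$ choose an irreducible $g\in\mathbb F[t]$ of degree $2h$. Put $\mathbb K=\mathbb F[t]/(g)$ and $q=Q^{2h}$. Define
$$\mathcal G=SL_2(\mathbb K),\qquad H=SL_2(\mathbb F),\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},$$
$$B=\left\{\begin{pmatrix}a&b+ct\\0&a^{-1}\end{pmatrix}:a\in\mathbb F^\times,\ b,c\in\mathbb F\right\}.$$

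Call the cosets in $\mathcal G/H$ *points* and those in $\mathcal G/B$ *blocks*. A point and a block are incident if they intersect. Each point lies in $Q+1$ blocks. Fix a representative $y$ of each block; the points of that block are $yu(ct)H$ for $c\in\mathbb F$. Let $N$ be the point–block incidence matrix and put $\mu=Q(Q+1)$. Then $NN^T\mathbf 1=\mu\mathbf 1$.

### 5.1 Results used

**(A) Drinfeld's Ramanujan bound, in Morgenstern's form [15].** Let $\mathcal T$ be the Bruhat–Tits tree of $SL_2(\mathbb F((1/t)))$, and let $\Gamma(g)\le SL_2(\mathbb F[t])$ be the principal congruence subgroup. Weight the vertices of $\Gamma(g)\backslash\mathcal T$ by the reciprocals of their stabilizer orders. Then the adjacency operator has norm at most $2\sqrt Q$ on the $L^2$-functions orthogonal to the indicators of both sides of the bipartition.

Morgenstern works with $PGL_2$. The comparison with $SL_2$, and the following description of the quotient, are in [3, §§2–3]. The first two levels of the quotient are $\mathcal G/H$ and $\mathcal G/B$. They have trivial stabilizers and are joined by the incidence relation above. Vertices of the first level have no other neighbours. Applying (A) to functions supported on the first level gives
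$$\|N^Tf\|^2\le4Q\|f\|^2\qquad(f\perp\mathbf 1).\tag{10}$$

**(B) The Weil representation [9].** For every nontrivial additive character $\Psi$ of $\mathbb K$, there is a representation $\omega$ of $\mathcal G$ on $\mathbb C^{\mathbb K}$ with the following properties. The element $u(b)$ acts by multiplication by $\Psi(bx^2)$. The element $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ acts by a scalar multiple of the Fourier transform with kernel $\Psi(2xy)$. We also use the classical fact that every nontrivial complex representation of $SL_2(\mathbb F_q)$ has dimension at least $(q-1)/2$.

**(C) Friedman's theorem [6].** For every even $r\ge4$ and all sufficiently large $s$, there is a simple $r$-regular graph on $s$ vertices whose adjacency matrix has norm at most $2\sqrt r$ on $\mathbf 1^\perp$.

### 5.2 A signed matrix

**Lemma 8.** There is a symmetric integer matrix $S$, indexed by the points, such that $|S|\le(\sqrt Q+1)NN^T$ entrywise, $\|S\|=\mu$, and $\mu$ is an eigenvalue of multiplicity at least $(q-1)/2$.

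*Proof.* Let $\psi$ be a nontrivial additive character of $\mathbb F$. Let $\eta$ be the quadratic character, with $\eta(0)=0$. Since $Q$ is an odd square, $\eta(-1)=1$, and the Gauss sum $\gamma=\sum_c\eta(c)\psi(c)$ equals $\pm\sqrt Q$, an integer.

Consider the symmetric matrix
$$Z=\big(1+\gamma\eta(c-c')\big)_{c,c'\in\mathbb F}.$$
The character $c\mapsto\psi(\xi c)$ is an eigenvector of $Z$. Its eigenvalue is $Q$ if $\xi=0$, and $\gamma^2\eta(\xi)=Q\eta(\xi)$ otherwise. So $\|Z\|=Q$, and the eigenvalue is $Q$ whenever $\xi$ is a square.

Place a copy of $Z$ on the points $yu(ct)H$ of each block, and let $S$ be the sum of these copies. The entrywise bound is immediate. Since each point lies in $Q+1$ blocks, $\|S\|\le\mu$. Moreover, $Sf=\mu f$ whenever the restriction of $f$ to every block is a combination of characters $\psi(\xi c)$ with $\xi$ a square. We now construct many such $f$.

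Represent elements of $\mathbb K$ as $x=\sum_{i<2h}x_it^i$. Put $\Psi(x)=\psi(x_{2h-1})$ and $W=\{x:\deg x<h\}$. Then $\Psi(xy)=1$ for $x,y\in W$, and $|W|^2=q$. So $W$ is its own annihilator.

It follows that the indicator $1_W$ is fixed by $u(\mathbb F)$ and is an eigenvector of $\omega(w)$. It is therefore fixed by $wu(\mathbb F)w^{-1}$ as well. These two subgroups generate $H$, so $1_W$ is $H$-invariant.

For each linear functional $\Lambda$ on $\mathbb C^{\mathbb K}$, we may thus define $f_\Lambda(yH)=\Lambda(\omega(y)1_W)$. For $x\in W$ and $c\in\mathbb F$ we have $\Psi(ctx^2)=\psi(cx_{h-1}^2)$. Hence
$$f_\Lambda(yu(ct)H)=\sum_{x\in W}\psi(c\,x_{h-1}^2)\,\Lambda(\omega(y)e_x).$$
Only square frequencies occur, so $Sf_\Lambda=\mu f_\Lambda$.

The space of all $f_\Lambda$ has the same dimension as the span of the orbit of $1_W$. This span is a nontrivial representation, because $u(t)$ moves $1_W$. Its dimension is therefore at least $(q-1)/2$. ∎

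### 5.3 A nonnegative matrix

The trace form on $\mathbb Q(\theta)$ is positive definite. For positive rational $a$, the four-square theorem shows that $a(x_1^2+\dots+x_4^2)$ is rationally equivalent to $x_1^2+\dots+x_4^2$. So $\mathbb Q(\theta)^4$ has an orthonormal basis over $\mathbb Q$. In this basis, multiplication by $\theta$ is a rational symmetric matrix whose eigenvalues are the conjugates of $\theta$.

Clearing denominators gives a symmetric integer matrix $F$ with largest eigenvalue $K_0\theta$, where $K_0$ is a positive integer. Let $e$ be its order and $a$ the largest absolute value of an entry. Put
$$T=S^2\otimes F,\qquad P=a(\sqrt Q+1)^2(NN^T)^2\otimes J_e.$$
Then $|T|\le P$ entrywise, and $P$ has constant row sums. The spectrum of $S^2$ lies in $[0,\mu^2]$. So the largest eigenvalue of $T$ is $\mu^2K_0\theta$, with multiplicity at least $m_h:=(q-1)/2$.

By (10), the eigenvalues of $P$ on $\mathbf 1^\perp$ are at most $16ae(\sqrt Q+1)^2Q^2$. Since $\mu^2\ge Q^4$, we can fix $Q$ so large that this is at most $\mu^2K_0\theta$. Now let
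$$Y=\begin{pmatrix}P+T&P-T\\P-T&P+T\end{pmatrix}.$$
This is a symmetric matrix of nonnegative integers. It acts as $2P$ on vectors $(f,f)$ and as $2T$ on vectors $(f,-f)$. It has constant row sums $D$, and its largest eigenvalue on $\mathbf 1^\perp$ is $\nu=2\mu^2K_0\theta$, with multiplicity at least $m_h$. Both $D$ and $\nu$ are independent of $h$. The order of $Y$ is
$$n_h=2e\,|\mathcal G/H|=\Theta(Q^{6h})=\Theta(m_h^3).$$

### 5.4 Graphs and lines

Fix any even $\kappa\ge\max(4,4D^2/\nu^2)$ and put $\lambda=\kappa\nu$. These choices give infinitely many integer multiples of $\theta$.

For $s$ large and $1\le i\le D$, let $R_i$ be the adjacency matrix of a $\kappa i$-regular graph on $s$ vertices given by (C). Put $R_0=0$. The block matrix $(R_{Y_{xy}})_{x,y}$ is the adjacency matrix of a simple $\kappa D$-regular graph on $n=sn_h$ vertices.

On vectors constant on each block, this matrix acts as $\kappa Y$. On their orthogonal complement, its norm is at most
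$$\max_x\sum_y2\sqrt{\kappa Y_{xy}}\le2\sqrt\kappa\,D\le\lambda.$$
Thus its largest eigenvalue on $\mathbf 1^\perp$ is $\lambda$, with multiplicity at least $m_h$.

Add $n'<n_h$ isolated vertices, and let $A$ be the resulting adjacency matrix. The vectors that sum to zero on both the old and the new vertices form an invariant subspace of $\lambda I-A+J/2$. On this subspace the matrix is positive semidefinite, with nullity at least $m_h$.

Now take a vector that is constant on each of the two parts, with sums $\xi$ and $\zeta$ respectively. The quadratic form at this vector is at least
$$-\frac{\kappa D}{n}\xi^2+\frac\lambda{n'}\zeta^2+\frac12(\xi+\zeta)^2,$$
where the middle term is omitted if $n'=0$. Since $\xi^2\le2(\xi+\zeta)^2+2\zeta^2$, this is nonnegative once $s\ge\max(4\kappa D,\,2\kappa D/\lambda)$.

So there is an $s_0$, independent of $h$, such that $\lambda I-A+J/2$ is positive semidefinite with nullity at least $m_h$ whenever $s\ge s_0$ and $0\le n'<n_h$.

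Given a large $d$, take the largest $h$ with $s_0n_h\le d$. Write $d+m_h=sn_h+n'$ with $0\le n'<n_h$. Then $s\ge s_0$, and the construction gives $d+m_h$ lines in $\mathbb R^d$. Since $n_h=\Theta(d)$, we have $m_h=\Theta(d^{1/3})$. ∎

## 6. Proof of Theorem 4

We start from graphs of large degree and reduce the degree without changing the multiplicity.

An *$r$-hub* is a connected graph of maximum degree at most $4$ with $r$ distinguished vertices, called *ports*, that satisfies two conditions:

* every port has degree at most $3$;
* for every $j\ge0$, the submatrix of $A^j$ on the ports is a linear combination of $I$ and $J$.

For example, $K_4$ is a $4$-hub. Forgetting some ports of a hub leaves a hub.

**Lemma 9.** For every $r\ge2$ there is an $r$-hub with at most $r^6$ vertices.

*Proof.* Suppose we have a $(q+2)$-hub, where $q$ is a prime power. Take one copy for each point and each line of a projective plane of order $q$. For each flag (incident point–line pair), join a port of the point copy to a port of the line copy, using each port at most once. Declare the $q^2+q+1$ unused ports of the point copies to be the new ports.

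We claim that this is a hub. Connectivity and the degree conditions are clear. Let $P$ and $\Lambda$ be the point–flag and line–flag incidence matrices. Walks between new ports that use no joining edge contribute a multiple of $I$.

Cut any other walk at its joining edges, and fix the lengths of the pieces. The matrix counting such walks is a scalar multiple of $PZ_1\cdots Z_iP^T$, where each factor $Z$ is a linear combination of $I$, $P^TP$ and $\Lambda^T\Lambda$. Since $PP^T=\Lambda\Lambda^T=(q+1)I$, this matrix is a polynomial in $P\Lambda^T\Lambda P^T=qI+J$. This proves the claim.

Iterating from $K_4$ gives, for each $q=2^{2^i}$, a $(q+2)$-hub with at most $q^3$ vertices. Indeed, the first two sizes are $4$ and $56$, and $2(q^2+q+1)\le q^3$ for $q\ge4$. Finally, choose such a $q$ with $r\le q\le r^2$. ∎

**Lemma 10.** Let $B$ be a connected $r$-regular graph with $r\ge2$ and $\lambda_2(B)\ge0$. Form $G$ by replacing each vertex with a copy of an $r$-hub $H$, and each edge with an edge between ports, using every port once. Then $\lambda_2(G)$ and $\lambda_2(B)$ have the same multiplicity.

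*Proof.* Let $\rho=\lambda_1(H)$. For $z\ge\rho$, the matrix $zI-A_H$ is positive definite on the non-ports. Its Schur complement onto the ports depends continuously on $z$.

For $z>\rho$, this Schur complement is the inverse of the port block of $\sum_jz^{-j-1}A_H^j$. It therefore has the form $a(z)I-b(z)J$ with $b(z)>0$. By continuity it has the form $aI-bJ$ at $z=\rho$ too. There it annihilates a positive vector, so $a(\rho)=rb(\rho)$.

Let $F$ be the adjacency matrix of the perfect matching formed by the new edges. Let $P$ be the incidence matrix between copies and ports. Then $F^2=I$, $PP^T=rI$ and $PFP^T=A_B$. The Schur complement of $zI-A_G$ onto all ports is $aI-F-bP^TP$.

Suppose $a>1$, and compare the two Schur complements of
$$\begin{pmatrix}aI-F&P^T\\P&b^{-1}I\end{pmatrix},$$
using $(aI-F)^{-1}=(aI+F)/(a^2-1)$. This shows that $zI-A_G$ has the same numbers of negative and zero eigenvalues as $\vartheta(z)I-A_B$, where
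$$\vartheta(z)=\frac{a^2-1}{b}-ra.$$

For large $z$, the matrix $zI-A_G$ is positive definite, so $a>1$ and $\vartheta>r$. Decrease $z$ until either $a=1$ or $z=\rho$. At that point $b>0$, and $\vartheta$ equals $-r$ or $-1/b$ respectively, so it is negative.

Hence some intermediate $z$ has $a>1$ and $\vartheta(z)=\lambda_2(B)$. At this $z$, the matrix $zI-A_G$ has exactly one negative eigenvalue, and its nullity is the multiplicity of $\lambda_2(B)$. ∎

*Proof of Theorem 4.* Let $t\ge2$, and let $q$ be a power of $2$ with $t^t\le q<2t^t$. Let $B$ be the Cayley graph of $\mathbb F_q^{t+1}$ with the $r=q(q-1)$ generators
$$c\,(1,x,\dots,x^t),\qquad c\in\mathbb F_q^\times,\ x\in\mathbb F_q.$$
This is the point graph of a Wenger graph, and the following computation is as in [4].

The characters of $\mathbb F_q^{t+1}$ correspond to polynomials $f$ of degree at most $t$. If $\psi$ is a nontrivial additive character of $\mathbb F_q$, the eigenvalue attached to $f$ is
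$$\sum_x\sum_{c\ne0}\psi(cf(x))=q\cdot\#\{x:f(x)=0\}-q.$$
So $B$ is connected, and $\lambda_2(B)=q(t-1)$ has multiplicity
$$m=(q-1)\binom qt\ge(q/t)^t\ge q^{t-1}.$$

Lemmas 9 and 10 give a connected graph of maximum degree at most $4$ with second eigenvalue multiplicity $m$. Its order satisfies $q^{t+1}\le n\le q^{t+13}$, so $n/m\le q^{14}$. Finally, $\log q=\Theta(t\log t)$ and $\log n=\Theta(t^2\log t)$. Therefore $\log q=O(\sqrt{\log n\log\log n})$. ∎

The exact order of $N_\alpha(d)-d$ for $k=\infty$ remains open, even for the angles obtained from $\theta=\sqrt2-1$ in Theorem 2.

## References

1. I. Balla, *Equiangular lines via matrix projection*, arXiv:2110.15842.
2. I. Balla and M. Bucić, *Equiangular lines via improved eigenvalue multiplicity*, arXiv:2409.16219.
3. L. Carbone, L. Cobbs and S. H. Murray, *Fundamental domains for congruence subgroups of $SL_2$ in positive characteristic*, arXiv:0909.0062.
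4. S. M. Cioabă, F. Lazebnik and W. Li, *On the spectrum of Wenger graphs*, J. Combin. Theory Ser. B 107 (2014).
5. V. Djaljapayan, Z.-Q. Liao and W.-H. Yu, *Real equiangular lines in dimensions 18–20 and sharp fixed-angle bounds*, arXiv:2611.34855 (includes a November 2026 account of the case $k=\infty$).
6. J. Friedman, *A proof of Alon's second eigenvalue conjecture and related problems*, Mem. Amer. Math. Soc. 195 (2008).
7. C. Ge and S. Liu, *Equiangular lines via nodal domains*, arXiv:2507.09511.
8. C. Ge and S. Liu, *New bounds for equiangular lines and Balla's conjecture*, arXiv:2606.29392.
9. P. Gérardin, *Weil representations associated to finite fields*, J. Algebra 46 (1977).
10. M. Haiman, C. Schildkraut, S. Zhang and Y. Zhao, *Graphs with high second eigenvalue multiplicity*, arXiv:2109.13131.
11. Z. Jiang and A. Polyanskii, *Forbidden subgraphs for graphs of bounded spectral radius, with applications to equiangular lines*, arXiv:1708.02317.
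12. Z. Jiang, J. Tidor, Y. Yao, S. Zhang and Y. Zhao, *Equiangular lines with a fixed angle*, Ann. of Math. 194 (2021), 729–743.
13. L. Levine and Y. Peres, *Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile*, Potential Anal. 30 (2009).
14. T. McKenzie, P. M. R. Rasmussen and N. Srivastava, *Support of closed walks and second eigenvalue multiplicity of graphs*, STOC 2021, 396–407.
15. M. Morgenstern, *Ramanujan diagrams*, SIAM J. Discrete Math. 7 (1994).
16. C. Schildkraut, *Equiangular lines and large multiplicity of fixed second eigenvalue*, arXiv:2302.12230.
17. Y. Zhao, *Equiangular lines and eigenvalue multiplicities*, arXiv:2410.20738.
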